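\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{introtheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\diff}{\operatorname{diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\homeo}{\operatorname{homeo}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\isom}{\operatorname{isom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\SF}{\operatorname{SF}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bY}{\mathbf{Y}}

\title[The Smale Conjecture for manifolds with circle actions]{The failure of
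the Smale conjecture for manifolds with circle actions above dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $M$ be a closed orientable manifold of dimension at least four that
admits a nontrivial smooth circle action. We prove that the identity
component of $\Diff(M)$ is not homotopy equivalent to a finite complex. When
the action has no fixed points, so that its orbits form a Seifert fibering,
the same holds for the identity component of $\Homeo(M)$. Nothing is assumed
about the fundamental group, homology or geometry of $M$. It follows that
above dimension three, the Smale Conjecture fails for every closed orientable
Riemannian manifold with infinite isometry group. The proof uses Smith theory
to show that for every large prime $p$, the homotopy groups in degrees $O(p)$
have total $p$-rank at least a fixed positive multiple of~$p^2$.
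\end{abstract}

\maketitle

For a closed connected smooth manifold $M$, write $\diff(M)$ and $\homeo(M)$
for the path components of the identity in the diffeomorphism group
$\Diff(M)$ and the homeomorphism group $\Homeo(M)$. When $M$ has a Riemannian
metric, $\isom(M)$ is the identity component of its isometry group
$\Isom(M)$. The weak form of the Smale Conjecture for $M$ is the assertion
that $\isom(M)\to\diff(M)$ is a homotopy equivalence. It holds for every
closed orientable irreducible $3$-manifold with a maximally symmetric metric,
by work of Hatcher \cite{H1,H2}, Ivanov \cite{Iv}, Gabai \cite{Ga},
Hong--Kalliongis--McCullough--Rubinstein \cite{HKMR}, McCullough--Soma
\cite{MS} and Bamler--Kleiner \cite{BK1,BK2,BK3}. For instance, it is shown
in \cite{MS} that for a non-Haken Seifert fibered space with hyperbolic base
orbifold, $\diff(M)$ has the homotopy type of the circle that rotates the
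fibers. We will show that nothing of this kind happens in any higher
dimension.

\begin{maintheorem}
Let $M$ be a closed connected orientable smooth manifold of dimension
$d\geq 4$ with a nontrivial smooth circle action. Then $\diff(M)$ is not
homotopy equivalent to a finite complex. If the action has no fixed points,
then neither is $\homeo(M)$.
\end{maintheorem}

The Main Theorem follows from an explicit lower bound. For an abelian group
$A$ and a prime $p$, let $A[p]$ be the subgroup annihilated by $p$, and put
\[r_p(A)=\dim_{\F_p}A/pA+\dim_{\F_p}A[p]\ ,\]
which may be infinite. After dividing the circle by a finite subgroup, we may
assume that it acts effectively. Throughout the paper, $\omega$ denotes the
largest order of a finite isotropy group.

\begin{introtheorem}\label{thm:rank}
Let $M$ be as in the Main Theorem. Let $\cD$ be $\diff(M)$, or be $\homeo(M)$
provided that the action has no fixed points. Then for every prime
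$p>180\,\omega$,
\[\sum_{j=1}^{7dp} r_p\bigl(\pi_j(\cD)\bigr)\;\geq\;
\Bigl\lfloor\frac{p}{10\,\omega}\Bigr\rfloor^2\ .\]
\end{introtheorem}

These results bear on both of the pictures that are described in \cite{MS}.
The first is the Smale Conjecture itself. It is now settled for all closed
orientable manifolds of dimension at least four that have continuous symmetry.

\begin{maincorollary}\label{coro:Smale}
Let $M$ be a closed connected orientable Riemannian manifold of dimension at
least $4$. If $\Isom(M)$ is infinite, then $\isom(M)\to\diff(M)$ is not a
homotopy equivalence. Indeed, $\diff(M)$ is not homotopy equivalent to any
Lie group.
\end{maincorollary}

\noindent The second concerns the space $\SF(M)$ of Seifert fiberings, which
is contractible for a closed orientable Seifert fibered $3$-manifold with
hyperbolic base orbifold \cite{MS}. One dimension higher, we find the
opposite.

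\begin{maincorollary}\label{coro:SF}
Let $M$ be a principal circle bundle over a closed orientable aspherical
$3$-manifold. Then no component of the space of fiberings equivalent to the
given one is contractible.
\end{maincorollary}

Earlier results of this kind treat particular classes of manifolds.
Antonelli, Burghelea and Kahn \cite{ABK} proved that $\diff(M)$ does not have
finite homotopy type for the spheres of dimension at least $7$ and for certain
other high-dimensional manifolds, and Lawson \cite{La} gave further examples.
In dimension four, Watanabe \cite{W1} disproved the Smale Conjecture for $S^4$
using Kontsevich's characteristic classes, and his method was extended by Lin
and Xie \cite{LX}. Infinitely generated groups of mapping classes were found
for $S^1\times S^3$ by Budney and Gabai \cite{BG1}, and for the product of the
Poincar\'e sphere with a circle by Watanabe \cite{W2}. Hyperbolic manifolds
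are treated in \cite{BG2}, in both the smooth and topological categories.
Gauge theory gives many other examples, for which see the survey \cite{Ko} and
the recent paper \cite{KPT}.

Those arguments draw on the homology, the fundamental group, or the
gauge-theoretic invariants of the manifold. Ours uses only the circle action,
and it is the same in all dimensions. Among $4$-manifolds it applies equally
to $S^4$, to $\C P^2$, to connected sums of copies of $S^1\times S^3$, and to
$S^1\times Y$ for every closed orientable $3$-manifold $Y$. The statement
about homeomorphisms applies to every principal circle bundle over a closed
orientable manifold of dimension at least $3$, and in particular to every
compact connected Lie group of dimension at least~$4$.

Several of our ingredients are borrowed. The families that we construct are
made by the parametrized Borromean surgery of Watanabe \cite{W1}, which
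descends from the clasper surgery of Goussarov and Habiro \cite{Hab}. Our
invariant is a mod $p$ relative of the equivariant triple intersection of
March\'e and Lescop \cite{Le}, which was applied to families in \cite{W2}. Its
evaluation follows the cut-and-paste method of Kuperberg and Thurston
\cite{KT}. The principle that the Borel construction of a $\Z/p$-space
remembers the fixed set goes back to Smith and Borel, and underlies the
Sullivan Conjecture, see \cite{Br,DW}. The new step is to apply that principle
to a cyclic power of $M\times M$, where the circle action provides a
substitute for the propagators of \cite{W1,W2}.

Our method has limits. It says nothing about manifolds without circle actions,
and we do not prove that the Smale Conjecture fails for all of them. We also
leave open the nonorientable case, and the case of $\homeo(M)$ when every
circle action on $M$ has a fixed point.

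Section~\ref{sec:sketch} outlines the argument. Sections~\ref{sec:products}
through~\ref{sec:proof} contain the proofs of Theorem~\ref{thm:rank} and the
Main Theorem, and the corollaries are deduced in Section~\ref{sec:Seifert}.

\section{Sketch of the proof of the Main Theorem}\label{sec:sketch}

Let $G$ be the subgroup of large prime order $p$ in the circle, and put
$k=d-3$. An $M$-bundle $E$ over $S^k$ whose structure group commutes with $G$
determines, by the Borel construction, an $M$-bundle over $S^k\times BG$. Thus
it gives an element of $\pi_k(\Map(BG,B\cD))$. We will produce on the order of
$p^2$ such elements that are independent modulo $p$, already on a skeleton of
$BG$ of dimension $O(p)$. Obstruction theory then gives
Theorem~\ref{thm:rank}. For a finite $H$-space, the sum in that theorem grows
at most linearly in $p$.

The elements are detected as follows. The graphs of the elements of $G$ are
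submanifolds of $M\times M$, disjoint except over the fixed set. A single
graph is not null-homologous, but any two of them cobound the manifold swept
out by an arc of the circle. So three disjoint arcs give three disjoint
cobordisms. When their dual cohomology classes extend over the family of
spaces $(M\times M)/G$ associated to $E$, the extensions have a triple product
$\Theta(E)\in\F_p$. This is set up in Sections~\ref{sec:products}
and~\ref{sec:cyclic}.

The definition of $\Theta(E)$ uses the action of $G$ on the fibers of $E$.
However, $(M\times M)/G$ is part of the fixed set of $G$ on the cyclic power
$(M\times M)^p/(\Z/p)$, and all homeomorphisms of $M$ act on the latter space.
The localization theorem will therefore show that $\Theta(E)$ vanishes
whenever the Borel construction of $E$ is trivial. If the circle has fixed
points, then we must first blow up the diagonal, and this is the reason for
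restricting to diffeomorphisms in that case.

The bundles $E$ are built in Section~\ref{sec:surgery}, by Borromean surgery
near a free orbit. Section~\ref{sec:lemmas} proves the localization statement
and computes $\Theta$ for these bundles, and Section~\ref{sec:proof} does the
counting.

\section{Triple products}\label{sec:products}

Except where de Rham forms are mentioned, cohomology means Alexander--Spanier
cohomology with coefficients in $\F_p$. All spaces to which we apply it are
metrizable, so their subspaces are taut \cite{Sp}. That is, $H^*(X,Z)$ is the
direct limit of the groups $H^*(X,U)$ over the open neighborhoods $U$ of $Z$.

A \emph{link system} is a space $X$ with closed subsets $L_1,L_2,L_3$ and
subsets $Z_i\subset X\setminus L_i$, such that $W=Z_1\cup Z_2\cup Z_3$
contains $L=L_1\cup L_2\cup L_3$. We write
\[A_i(X)=H^*(X\setminus L_i,Z_i)\ .\]
Classes $q_i\in A_i(X)$ have a \emph{triple product}
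$q_1q_2q_3\in H^*(X,W)$. To define it, lift $q_i$ to
$H^*(X\setminus L_i,U_i)$ for an open neighborhood $U_i$ of $Z_i$, and put
$U=U_1\cup U_2\cup U_3$. The cup product of the lifts lies in
$H^*(X\setminus L,U\setminus L)$. This equals $H^*(X,U)$ by excision, and we
take the image in $H^*(X,W)$. By tautness, the result does not depend on the
lifts. It is trilinear, and is natural for maps $X'\to X$ that carry
$(X'\setminus L_i',Z_i')$ into $(X\setminus L_i,Z_i)$ for each $i$.

If $Z_i\subset Z_i'\subset X\setminus L_i$, we say that $q_i$ \emph{vanishes
on} $Z_i'$ when it lifts to $H^*(X\setminus L_i,Z_i')$. If each $q_i$ vanishes
on a set $Z_i'$, then the triple product lifts to
$H^*(X,Z_1'\cup Z_2'\cup Z_3')$. In particular, it is zero when these sets
cover $X$. We say that $q_1,q_2,q_3$ are \emph{disjointly supported} if $q_i$
vanishes on $X\setminus Q_i$, for pairwise disjoint closed sets $Q_i$ that
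contain $L_i$ and miss $Z_i$.

\begin{lemma}\label{lem:bundle}
Let $X\to S^k$ be a locally trivial bundle of link systems, with fiber $Y$
over the basepoint. Suppose that $q_i,q_i'\in A_i(X)$ have the same
restriction to $Y$ for each $i$, and that the three restrictions are
disjointly supported. Then $q_1q_2q_3=q_1'q_2'q_3'$.
\end{lemma}

\begin{proof}
Changing one factor at a time, it suffices to show that $rq_2q_3=0$ when
$r\in A_1(X)$ restricts to zero on $Y$. Trivialize the bundle over a disk
$D\subset S^k$, and let $u$ generate $H^k(D,\partial D)$. By the Wang
sequence, $r$ is the image of a class $r_0\times u$ with $r_0\in A_1(Y)$. Over
$D$, the classes $q_2$ and $q_3$ are pulled back from $Y$. So $rq_2q_3$ is the
image of $\pm\bigl(r_0\,(q_2|_Y)(q_3|_Y)\bigr)\times u$. This is zero, because
$Y\setminus Q_2$ and $Y\setminus Q_3$ cover $Y$.
\end{proof}

\begin{lemma}\label{lem:linking}
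Suppose that $W$ is closed in $X$, that the $L_i$ are disjoint and open in
$W$, and that $Z_i=W\setminus L_i$. Then $q_1q_2q_3$ depends only on the
images of the $q_i$ in $H^*(X\setminus L_i)$.
\end{lemma}

\begin{proof}
If $q_1$ has image zero, then $q_1=r+r'$, where $r$ is the coboundary of a
class on $L_2$ and $r'$ is the coboundary of a class on
$W\setminus(L_1\cup L_2)$. The class $r$ vanishes outside any given
neighborhood of $L_2$, while $q_3$ vanishes on some neighborhood of $L_2$.
Hence $rq_2q_3=0$. Using $q_2$ in place of $q_3$, we find that $r'q_2q_3=0$.
\end{proof}

Suppose that the $L_i$ are disjoint spheres, each lying in a ball in a closed
oriented $d$-manifold, and that their pairwise linking numbers are zero. A
chain bounded by $L_i$ in its ball defines a \emph{linking class} in the
cohomology of the complement of $L_i$. By Lemma~\ref{lem:linking}, the three
linking classes have a well-defined triple product, and its integral is the
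\emph{triple linking number}. It is zero if two of the balls are disjoint.

For us, the \emph{Borromean rings} in a $d$-ball consist of two
$(d-2)$-spheres $\beta_2$ and $\beta_3$ bounding disjoint disks, and a circle
$\beta_1$ that crosses these disks four times so as to spell the commutator of
their meridians. The pairwise linking numbers vanish. After tubing the two
disks along $\beta_1$ to make them miss it, they meet in a single meridian
sphere of $\beta_1$. So the triple linking number is $\pm1$.

\section{Cyclic powers}\label{sec:cyclic}

From now on, $M$ and $\cD$ are as in Theorem~\ref{thm:rank}, $M$ is oriented,
$p>180\,\omega$ is prime, and $k=d-3$. We write the circle as $T=\R/p\Z$, with
subgroup $G=\Z/p\Z$. The action is written $t\cdot x$, and $\sigma$ is the
diffeomorphism by which $1\in G$ acts. Let $F$ be the fixed set of $T$, which
may be empty. The weights of $T$ at points of $F$ have absolute value at most
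$\omega$. If $0<|t|<p/\omega$, or if $t$ is a nonzero element of $G$, then $t$
fixes no point of $M\setminus F$ and no nonzero normal vector to $F$.

Fix a triple of integers $c=(c_1,c_2,c_3)$ such that the intervals
$J_i=[c_i,c_i+1]$ are pairwise disjoint and lie in $[0,p/\omega)$. We first
define a link system $\bY$ on which the whole group $\cD$ acts. Its definition
does not involve the circle action.

Let $P=M^{\Z/p}\times M^{\Z/p}$, with points
$(\mathbf{x},\mathbf{y})$, and let $\Delta\cong M$ be the diagonal on which
all $2p$ coordinates agree. The cyclic shift $s$, given by
$(s\mathbf{x})_r=x_{r+1}$, acts simultaneously on both factors. When
$\cD=\diff(M)$, let $\widehat P$ be the real oriented blow-up of $P$ along
$\Delta$. Its boundary consists of the rays $[\xi,\eta]$ in the normal spaces
\[\bigl((T_xM)^{\Z/p}\oplus(T_xM)^{\Z/p}\bigr)/T_xM\ .\]
When $\cD=\homeo(M)$, let $\widehat P=P\setminus\Delta$, which has empty
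boundary.

For an integer $a$, let $\mathbf{D}_a$ be the closure in $\widehat P$ of
$\{\mathbf{y}=s^a\mathbf{x}\}\setminus\Delta$. On $\partial\widehat P$ we can
interpolate between these sets. Sending $s$ to
$(e^{2\pi iw/p})_{0\leq w<p/2}$ identifies $\R[s]/(s^p-1)$ with
$\R\times\C^{(p-1)/2}$. For $t\in\R$, let $u_t(s)$ be the element that
corresponds to $(e^{2\pi iwt/p})_{0\leq w<p/2}$. Then $u_t(1)=1$, and
$u_a(s)=s^a$ for integers $a$. Put
\[\mathbf{L}_i=\mathbf{D}_{c_i}\cup\mathbf{D}_{c_i+1}\ ,\qquad
\mathbf{S}_i=\bigl\{[\xi,\eta]\in\partial\widehat P\;\big|\;
\eta=u_t(s)\xi\text{ for some }t\in J_i\bigr\}\ .\]
Let $\mathbf{W}$ be the union of the three $\mathbf{L}_i$, the boundary
$\partial\widehat P$, and the fixed set of $s$. Put
$\mathbf{Z}_i=\mathbf{W}\setminus(\mathbf{L}_i\cup\mathbf{S}_i)$. Now delete
from $\widehat P$ the closed set $\bigcap_i(\mathbf{L}_i\cup\mathbf{S}_i)$,
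and divide by the action of $s$. The result is a space $\bY$, and the images
of the $\mathbf{L}_i$ and $\mathbf{Z}_i$ make it a link system. The diagonal
action of $\cD$ on $P$ induces a continuous action on this link system.

Next we examine the fixed set of the subgroup $G\subset\cD$. It is the union,
over $m\in\Z/p$, of the images of the closed sets $\{z\;|\;\sigma z=s^mz\}$.
Two of these sets meet only in points fixed by $s$. We need only the set $C$
for which $m=1$. The map
\[(x,y)\mapsto\bigl((\sigma^rx)_r,(\sigma^ry)_r\bigr)\]
identifies $C$ with the blow-up of $M\times M$ along the diagonal copy of $F$,
and $s$ acts on it as $\sigma\times\sigma$. Of course $C=M\times M$ if $F$ is
empty. At a point of $F$, the operator $u_t(\sigma)$ on the tangent space is
the action of $t\in T$, because the weights are smaller than $p/2$ in absolute
value.

Let $\widehat M$ be the blow-up of $M$ along $F$. The map
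$(t,x)\mapsto(x,t\cdot x)$ extends to embeddings $J_i\times\widehat M\to C$,
whose images $\widetilde Q_i$ are pairwise disjoint. By what we have just
said,
\begin{itemize}
\item $\mathbf{L}_i\cap C$ is the image of $\partial J_i\times\widehat M$,
\item $\mathbf{S}_i\cap C=\widetilde Q_i\cap\partial C$, and
\item $s$ acts freely on $\widetilde Q_i$, preserving its coorientation.
\end{itemize}
In particular no point of $C$ was deleted, and $Y=C/\langle s\rangle$ is a
compact subset of $\bY^G$. It inherits a link system, whose sets we denote by
$L_i$, $Z_i$ and $W$. The image $Q_i\subset Y$ of $\widetilde Q_i$ misses
$Z_i$, and a neighborhood of $Q_i$ in $\bY^G$ is a manifold contained in $Y$.
So $Q_i\setminus L_i$, which has codimension $d-1$, has a Thom class
\[q_i^0\in A_i(\bY^G)\ .\]
We use the same symbol for its restriction to $Y$. The three classes $q_i^0$
are disjointly supported.

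Choose an invariant neighborhood $U\cong T\times\R^{d-1}$ of a free orbit. Let
$\cZ$ be the group of elements of $\diff(M)$ that commute with $G$ and have
compact support in $U$. An element of $\pi_k(B\cZ)$ is represented by a bundle
$E\to S^k$ whose fiber over the basepoint is $M$. Since $\cZ$ preserves $Y$,
there is an associated bundle of link systems $Y_E\to S^k$. The complement of
$W$ in $Y_E$ is an oriented manifold of dimension $2d+k=3d-3$.

We call $E$ \emph{admissible} for $c$ if each $q_i^0$ extends to a class
$q_i\in A_i(Y_E)$. In that case we define
\[\Theta_c(E)=\int_{Y_E}q_1q_2q_3\ \in\ \F_p\ .\]
By Lemma~\ref{lem:bundle}, this is independent of the extensions. Extensions
for two bundles can be glued over $S^k\vee S^k$ and pulled back by the pinch
map, and an extension can be pulled back by a reflection of $S^k$. Hence the
admissible elements form a subgroup of $\pi_k(B\cZ)$, on which $\Theta_c$ is a
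homomorphism.

\section{Equivariant Borromean surgery}\label{sec:surgery}

Let $V$ be the boundary connected sum of $S^1\times D^{d-1}$ and two copies of
$S^{d-2}\times D^2$, with core spheres $\ell_1,\ell_2,\ell_3$. Let $V^+$ be
obtained from $V$ by attaching a $2$-handle that cancels the $1$-handle.

Suppose that $\widetilde V\to S^k$ is a $V$-bundle trivialized near the
boundary. We write $\widehat V$ for the quotient in which
$\partial V\times S^k$ is collapsed to $\partial V$. It contains the fiber
$V$. Since $\dim\partial V<2d-4$, the fundamental class of $\widetilde V$
defines an absolute class $[\widehat V]\in H_{2d-3}(\widehat V)$. The next
lemma describes the surgery of \cite{W1} in the form that we will use.

\begin{lemma}\label{lem:model}
There is a smooth $V$-bundle $\widetilde V\to S^k$, trivialized near the
boundary, with the following properties.
\begin{enumerate}[\rm (i)]
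\item The classes dual to $\ell_1,\ell_2,\ell_3$ extend to integral classes
$v_1,v_2,v_3$ on $\widehat V$, and
$\langle v_1v_2v_3,[\widehat V]\rangle=\pm1$.
\item The induced $V^+$-bundle is trivial relative to the boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N^+\subset\R^{d-1}$ be a closed ball with a small open ball removed. Form
$N$ by removing in addition a tubular neighborhood of a standard properly
embedded $(d-3)$-disk. Then $N\simeq S^1\vee S^{d-2}$, and
$\pi_{d-2}(N)=\Z[\tau^{\pm1}]\,\iota$. The generators of $H^1(N;\Z)$ and
$H^{d-2}(N;\Z)$ are dual to a disk and an arc that are disjoint. So they are
represented by closed forms $\alpha_1$ and $\alpha_2$ with disjoint supports.

Put $A=I\times S^k$ and $A_0=(\partial I\times S^k)\cup(I\times\{*\})$, so
that $A/A_0=S^{d-2}$. Choose a smooth map $f\colon A\to\operatorname{Int}N$,
constant near $A_0$, that represents $\tau\iota-\iota$. For small $\epsilon$,
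define
\[\widetilde V=\bigl\{(a,z)\in A\times N\;\big|\;|z-f(a)|\geq\epsilon\bigr\}\ .\]
The fiber over the basepoint of $S^k$ is the exterior in $D^d$ of a trivial
tangle consisting of a $(d-2)$-disk and two arcs, which is $V$. Along the
moving arc, the boundary is trivialized by $z-f(a)$. Replacing $N$ by $N^+$
attaches the canceling $2$-handle. Since $f$ is null-homotopic in $N^+$, this
proves~(ii).

The integral cohomology groups of $V$ and of $(\widehat V,V)$ are free, and
the latter vanish in degrees $1$ and $d-2$. So it suffices to prove (i) with
real coefficients, using closed forms on $\widetilde V$ whose restrictions to
$\partial V\times S^k$ are pulled back from $\partial V$.

Write $f^*\alpha_1=dg_1$ and $f^*\alpha_2=dg_2$, where the $g_j$ vanish near
$A_0$. For the evident choice of $f$, the form $dg_2$ is supported on two
disks, over which its integrals are $1$ and $-1$. The function $g_1$ is
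constant on each of these disks, with values that differ by $1$. Thus
$\int_Ag_1\,dg_2=\pm1$.

Deform the projection $\widetilde V\to N$ near the graph of $f$ to a map $\pi$
that equals $f(a)$ on the collar $\{|z-f(a)|\leq2\epsilon\}$. Let $\rho$ be a
function of $|z-f(a)|$ that is supported in this collar and equals $1$ near
its inner end. For $j=1,2$, put $v_j=\pi^*\alpha_j-d(\rho g_j)$. For $v_3$,
pull back the volume form of total mass $1$ on $S^{d-2}$ by the direction of
$z-f(a)$. Since $f$ is null-homologous in $N$, we can correct this form by an
exact form supported near $A\times\partial N$, so that it has the required
behavior on the boundary.

The product $v_1\wedge v_2$ vanishes outside the collar. On the collar it is
$d(\lambda g_1)\wedge d(\lambda g_2)$, where $\lambda=1-\rho$. Integrating
$v_3$ over the normal spheres and applying Stokes' Theorem gives
\[\int_{\widetilde V}v_1\wedge v_2\wedge v_3
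=\pm\int_{A\times[0,1]}d(\lambda g_1)\wedge d(\lambda g_2)
=\pm\int_Ag_1\,dg_2=\pm1\ .\qedhere\]
\end{proof}

Now let $n=(n_1,n_2,n_3)$ be a triple of distinct elements of $G$. Choose a
ball $O\subset U$ whose $G$-translates are disjoint, and Borromean rings
$\beta_1,\beta_2,\beta_3$ in $O$. Put
\[\ell_j=(-n_j)\cdot\beta_j\ .\]
These spheres lie in three different translates of $O$, and all $3p$ of their
translates are disjoint. Join them by two arcs in $U$. If the arcs are in
general position, then a thin regular neighborhood of the union is a copy of
$V$ whose translates $hV$, for $h\in G$, are disjoint. Define $E_n\to S^k$ by
replacing each $hV\times S^k$ in $M\times S^k$ with the corresponding
translate of $\widetilde V$.

The circle $\ell_1$ bounds an embedded disk in its own ball, and by general
position the disk can be chosen to miss the interiors of the two arcs. So the
embedding of $V$ extends to $V^+$, although $V^+$ may meet the other
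translates. By Lemma~\ref{lem:model}(ii), the class of $E_n$ in
$\pi_k(B\Diff(M))$ is a sum of $p$ trivial classes. We conclude that
\emph{$E_n$ defines an element of $\pi_k(B\cZ)$ whose image in $\pi_k(B\cD)$
is trivial.}

\section{Two key lemmas}\label{sec:lemmas}

The first lemma of this section shows that $\Theta_c$ is an obstruction to the
triviality of the Borel construction. The second computes it for the bundles
$E_n$.

Give $BG=S^\infty/G$ its usual cell structure, with $j$-skeleton $B_j$, and
let $e$ generate $H^2(BG)$. Put $\nu=6pd+7$, so that $B_\nu$ is the lens space
$S^\nu/G$. For a bundle $E$ with structure group $\cZ$, the group $G$ acts on
$E$ fiberwise, and $E\times_GS^\nu$ is an $M$-bundle over $S^k\times B_\nu$.

\begin{lemma}\label{lem:localization}
Let $E$ be admissible for $c$. Suppose that there is an isomorphism
\[E\times_GS^\nu\;\cong\;S^k\times(M\times_GS^\nu)\]
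of bundles over $S^k\times B_\nu$ with structure group $\cD$, which is the
identity over $\{*\}\times B_\nu$. Then $\Theta_c(E)=0$.
\end{lemma}

\begin{proof}
We use the localization theorem in the following form
\cite[Chapter~VII, \S1]{Br}. If $X$ is a locally compact separable metrizable
$G$-space of dimension at most $D$, then restriction
$H^j_G(X)\to H^j_G(X^G)$ in Borel cohomology is an isomorphism for $j>D$. By
the Five Lemma, the same holds for a pair of such spaces when $j>D+1$.

Apply this with $D=2pd$, and put $b=pd+1$. The class $q_i^0\times e^b$ on
$\bY^G\times BG$ is the restriction of a class
\[\mathbf{q}_i\in H^{d-1+2b}_G(\bY\setminus\mathbf{L}_i,\mathbf{Z}_i)\ .\]
The triple product $\mathbf{q}_1\mathbf{q}_2\mathbf{q}_3$ lies in
$H_G^*(\bY,\mathbf{W})$. Its restriction to the fixed set is zero, since the
$q_i^0$ are disjointly supported. By localization again,
$\mathbf{q}_1\mathbf{q}_2\mathbf{q}_3=0$.

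Let $\bY_E$ be the $\bY$-bundle associated to $E$. Since $\cD$ acts on $\bY$,
the given isomorphism induces the middle map in the sequence of maps of link
systems
\[Y_E\times B_\nu\;\subset\;\bY_E\times_GS^\nu\;\cong\;
S^k\times(\bY\times_GS^\nu)\;\longrightarrow\;\bY\times_GS^\nu\ .\]
Pulling back the $\mathbf{q}_i$ gives classes $q_i'\in A_i(Y_E\times B_\nu)$
with $q_1'q_2'q_3'=0$. Over the basepoint of $S^k$, the class $q_i'$ restricts
to $q_i^0\times e^b$.

Let $q_i\in A_i(Y_E)$ extend $q_i^0$. Lemma~\ref{lem:bundle}, applied to the
bundle $Y_E\times B_\nu\to S^k$, shows that
\[(q_1q_2q_3)\times e^{3b}=q_1'q_2'q_3'=0\ .\]
As $6b<\nu$, the class $e^{3b}$ is nonzero on $B_\nu$. Therefore
$q_1q_2q_3=0$.
\end{proof}

\begin{lemma}\label{lem:formula}
The bundle $E_n$ is admissible for every $c$. Moreover, $\Theta_c(E_n)$ is a
sum of terms $\pm1$, one for each choice of endpoints $a_i\in\partial J_i$ and
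of a sign $\delta$ such that $\{\delta a_1,\delta a_2,\delta a_3\}$ is a
translate of $\{n_1,n_2,n_3\}$ in $G$.
\end{lemma}

\begin{proof}
Let $M_0$ be the complement of the interiors of the $hV$. Choosing
representatives for the orbits of $s$, we decompose $Y$ into
\begin{itemize}
\item the \emph{blocks} $R_h=V\times hV$, for $h\in G$,
\item the two pieces $V\times M_0$ and $M_0\times V$, and
\item the part $Y_0$ lying over $(M_0\times M_0)/G$.
\end{itemize}
The boundary of $C$ and the fixed points of $s$ lie over $Y_0$, away from the
other pieces. The set $L_i$ meets $R_h$ only when $h\in\partial J_i$, and then
it meets it in the graph of $h$. Correspondingly, $Y_E$ is the union of
bundles $\widetilde R_h$ with fiber $R_h$ and the space
\[Y_E'=(Y_0\times S^k)\cup(\widetilde V\times M_0)\cup
(M_0\times\widetilde V)\ .\]
Collapsing the factor $S^k$ in the first piece defines a map
\[\kappa\colon Y_E'\longrightarrow
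\widehat Y=Y_0\cup(\widehat V\times M_0)\cup(M_0\times\widehat V)\ .\]

\smallskip
\noindent\emph{Step 1: Normalizing $q_i^0$.}
Suppose that $h\notin\partial J_i$. The group $H_{d-1}(R_h)$ is generated by
products $\ell_j\times h\ell_{j'}$ of a circle and a $(d-2)$-sphere, in either
order. Up to sign, the value of $q_i^0$ on such a product is the intersection
number of the cylinder $J_i\cdot\ell_j$ with $h\ell_{j'}$. Since
$U\simeq S^1$, the cylinder is homologous relative to its ends to a difference
of chains bounded by these ends in their own balls. So the value is a
difference of linking numbers of distinct translates of the Borromean
components, and it is zero. Thus $q_i^0$ has image zero in $H^*(R_h)$. The set
$Z_i\cap R_h$ is either empty or the graph of $h$, which is a retract of
$R_h$. It follows that $q_i^0$ vanishes on
\[Z_i'=Z_i\cup\bigcup_{h\notin\partial J_i}R_h\ .\]
Fix a lift of $q_i^0$ to $H^*(Y\setminus L_i,Z_i')$.

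Let $\partial_iM_0$ be the union of the $h\,\partial V$ with
$h\notin\partial J_i$. The piece $V\times M_0$ meets $Z_i'$ in
$V\times\partial_iM_0$. It meets $L_i$ only over the other two components of
$\partial M_0$, so removing $L_i$ does not change its cohomology. By the
K\"unneth Theorem, the lift restricts on this piece to
\begin{equation}\label{eq:Kunneth}
\sum_{j=0}^3v_j\times\eta_{ij}\ ,\qquad
\eta_{ij}\in H^*(M_0,\partial_iM_0)\ ,
\end{equation}
where $v_0=1$. For $j\geq1$, the image of $\eta_{ij}$ in $H^*(M_0)$ is dual to
the cylinder $J_i\cdot\ell_j$. Up to sign, it is therefore the difference of
the linking classes of $(c_i+1)\cdot\ell_j$ and $c_i\cdot\ell_j$. The same
description applies on $M_0\times V$, with $-J_i$ in place of $J_i$.

\smallskip
\noindent\emph{Step 2: Extending over $Y_E$.}
By Lemma~\ref{lem:model}(i), formula~\eqref{eq:Kunneth} makes sense on
$\widehat V\times M_0$, and likewise for $M_0\times\widehat V$. The
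Mayer--Vietoris sequence gives a relative class $\widehat q_i$ on
$\widehat Y\setminus L_i$ that is given by these formulas and agrees with our
lift on $\widehat Y\cap Y$. Pull it back by $\kappa$. The result is a class
relative to the boundaries of the $\widetilde R_h$ with
$h\notin\partial J_i$, so it extends by zero over these. It also extends over
the fiber $Y$, by the chosen lift.

It remains to extend over the two bundles $\widetilde R_h$ with
$h\in\partial J_i$, relative to their boundaries and to the fiber. For each of
them, the obstruction lies in
\[H^{d-k}(R_h\setminus L_i,\partial R_h\setminus L_i)\;\cong\;
H_{2d-3}(V\times V,\text{diagonal})\ ,\]
where we have used Poincar\'e--Lefschetz duality and $d-k=3$. This group is
zero, because $H_{2d-3}(V\times V)=0$ and $H_{2d-4}(V)=0$. So $q_i^0$ extends
to a class $q_i\in A_i(Y_E)$, and $E_n$ is admissible.

\smallskip
\noindent\emph{Step 3: Evaluating the product.}
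The sets $\partial J_i$ are disjoint, so on each $\widetilde R_h$ at least two
of the $q_i$ vanish. The triple product can therefore be computed on $Y_E'$,
relative to $W$ and the boundaries of the blocks. There it is the pullback of
$\widehat q_1\widehat q_2\widehat q_3$. Since $\dim Y_0=2d<3d-3$, the map
$\kappa$ takes the fundamental class to
$\pm[\widehat V]\times[M_0]\pm[M_0]\times[\widehat V]$. The first of these two
terms contributes
\[\sum_{j_1,j_2,j_3}\pm\,
\bigl\langle v_{j_1}v_{j_2}v_{j_3},[\widehat V]\bigr\rangle
\int_{M_0}\eta_{1j_1}\eta_{2j_2}\eta_{3j_3}\ .\]
If some $j_i$ is $0$, then $v_{j_1}v_{j_2}v_{j_3}$ has degree at most $2d-4$,
so the summand vanishes.

The integral over $M_0$ is a triple product for the link system on $M$ whose
$i$th link is $\partial J_i\cdot V$ and whose set $W$ is $\bigcup_hhV$. By
Lemma~\ref{lem:linking}, we may replace each $\eta_{ij}$ by the difference of
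linking classes found in Step~1. Trilinearity and naturality then express the
integral as a signed sum, over the endpoints $a_i\in\partial J_i$, of the
triple linking numbers of the three spheres
\[a_i\cdot\ell_{j_i}=(a_i-n_{j_i})\cdot\beta_{j_i}\ .\]
Such a number is zero unless the spheres lie in a single translate of $O$,
that is, unless $a_i-n_{j_i}$ is independent of $i$. In that case the $j_i$
are distinct, since the $a_i$ are. The spheres then form the Borromean rings,
so their triple linking number is $\pm1$, and
$\langle v_{j_1}v_{j_2}v_{j_3},[\widehat V]\rangle=\pm1$ by
Lemma~\ref{lem:model}(i). The endpoints $a_i$ determine the $j_i$, because no
nontrivial translation of $G$ preserves a three-element subset.

This accounts for the terms with $\delta=1$. In the same way,
$[M_0]\times[\widehat V]$ contributes those with $\delta=-1$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

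Put $m=\lfloor p/10\omega\rfloor$. Since $p>180\,\omega$, we have
$3m+6<p/3\omega$. For each of the $m^2$ pairs of integers $(u,w)$ with
\[2\leq u\leq m+1\ ,\qquad m+5\leq w\leq2m+4\ ,\]
define
\[c(u,w)=(0,\,u,\,u+w)\ ,\qquad n(u,w)=(0,\,u+1,\,u+w)\ .\]
Each $c(u,w)$ satisfies the conditions of Section~\ref{sec:cyclic}. Let
$\Gamma\subset\pi_k(B\cZ)$ be the subgroup generated by the $E_{n(u,w)}$. By
Lemma~\ref{lem:formula}, the invariants $\Theta_{c(u,w)}$ define a
homomorphism $\Theta\colon\Gamma\to\F_p^{\,m^2}$.

\begin{lemma}\label{lem:onto}
The homomorphism $\Theta$ is surjective.
\end{lemma}

\begin{proof}
A choice of endpoints for $c(u,w)$ has the form $a_i=c_i+\epsilon_i$ with
$\epsilon_i\in\{0,1\}$. Its successive gaps are
\[(u+\epsilon_2-\epsilon_1,\;w+\epsilon_3-\epsilon_2)\ ,\]
while those of $n(u',w')$ are $(u'+1,\,w'-1)$. In both cases the first gap is
at most $m+2$, the second is at least $m+4$, and the remaining gap around $G$
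is the largest of the three. So no term with $\delta=-1$ occurs in
$\Theta_{c(u,w)}(E_{n(u',w')})$, and a term with $\delta=1$ occurs exactly
when the two pairs of gaps agree. In that event,
\[u'-w'=u-w+(2\epsilon_2-\epsilon_1-\epsilon_3-2)\leq u-w\ .\]
Equality holds only for $(\epsilon_1,\epsilon_2,\epsilon_3)=(0,1,0)$, which
gives $(u',w')=(u,w)$. When the pairs are ordered by $u-w$, the matrix of
values is therefore triangular, with diagonal entries $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Multiplication is a homomorphism $\cZ\times G\to\cD$. It induces a map
$B\cZ\to\Map(BG,B\cD)$, and hence homomorphisms
\[\Gamma\longrightarrow\pi_k\bigl(\Map(B_j,B\cD)\bigr)\qquad(j\geq0)\ ,\]
where the basepoint classifies the Borel construction of $M$. Let $\Gamma_j$
be the kernel. We saw in Section~\ref{sec:surgery} that $\Gamma_0=\Gamma$. By
Lemma~\ref{lem:localization}, $\Theta$ vanishes on $\Gamma_\nu$.

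Let $j\geq1$. An element of $\Gamma_{j-1}$ gives a map
$S^k\times BG\to B\cD$, together with a homotopy over $S^k\times B_{j-1}$,
relative to the basepoint of $S^k$, to the map that is constant in the $S^k$
direction. The obstruction to continuing the homotopy over the $j$-cell is a
cocycle on $BG$, with coefficients in $\pi_{k+j}(B\cD)$. These coefficients
are untwisted, since $B\cD$ is simply connected. By obstruction theory,
$\Gamma_{j-1}/\Gamma_j$ is thus a subquotient of
\[H^j\bigl(G;\pi_{k+j-1}(\cD)\bigr)\ .\]
For a trivial $G$-module $A$, the group $H^j(G;A)$ is $A[p]$ or $A/pA$
according as $j$ is odd or even. Together with Lemma~\ref{lem:onto}, this
gives
\[m^2\;\leq\;\sum_{j=1}^{\nu}\dim_{\F_p}\bigl(\Gamma_{j-1}/\Gamma_j\bigr)
\;\leq\;\sum_{j=1}^{\nu}r_p\bigl(\pi_{k+j-1}(\cD)\bigr)\ .\]
Finally, $k\geq1$ and $k+\nu-1=6pd+d+3\leq7dp$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
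Suppose that $\cD$ is homotopy equivalent, or only weakly equivalent, to a
finite complex. It is a connected $H$-space, so by the theorems of Hopf and
Cartan--Serre there is a rational homology equivalence to $\cD$ from a product
of some number $r$ of odd-dimensional spheres. Both spaces are simple and have
finitely generated total homology. So for all large $p$, this map is an
isomorphism on homotopy groups localized at $p$.

By \cite[Theorem~13.4]{To}, for an odd prime $p$ and $0<j<2p(p-1)-2$, the
$p$-primary part of $\pi_{2l+1+j}(S^{2l+1})$ is $0$ or $\Z/p$. Hence for all
large $p$ we have $r_p(\pi_j(\cD))\leq2r$ whenever $j\leq7dp$. The sum in
Theorem~\ref{thm:rank} is then at most $14rdp$. This is smaller than
$\lfloor p/10\omega\rfloor^2$ when $p$ is large, a contradiction.
\end{proof}

\section{The Smale Conjecture and spaces of Seifert fiberings}
\label{sec:Seifert}

\begin{proof}[Proof of Corollary~\ref{coro:Smale}]
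The group $\Isom(M)$ is a compact Lie group acting smoothly and effectively.
If it is infinite, then it contains a circle, so the Main Theorem applies.
Every connected Lie group is homotopy equivalent to a maximal compact
subgroup, and so to a finite complex.
\end{proof}

For a manifold $M$ fibered by circles, let $\Diff_f(M)$ be the group of
diffeomorphisms that take fibers to fibers. Following \cite{HKMR,MS}, the
space of fiberings equivalent to the given one is $\Diff(M)/\Diff_f(M)$. We
understand this as the homotopy quotient, that is, as the homotopy fiber of
$B\Diff_f(M)\to B\Diff(M)$. If one of its components is contractible, then
$\Diff_f(M)\to\Diff(M)$ is an isomorphism on $\pi_j$ for all $j\geq1$.

\begin{proof}[Proof of Corollary~\ref{coro:SF}]
Let $\Sigma$ be the base $3$-manifold. A connection on $M\to\Sigma$ lifts
isotopies of $\Sigma$, so $\Diff_f(M)\to\Diff(\Sigma)$ is a fibration over its
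image. The fiber is the group of vertical diffeomorphisms, whose identity
component is weakly equivalent to that of $\Map(\Sigma,S^1)$, and hence to
$S^1$. By the three-dimensional results quoted at the beginning of the paper,
$\diff(\Sigma)$ is homotopy equivalent to a torus or a point. So
$\pi_1(\Diff_f(M))$ is finitely generated, and $\pi_j(\Diff_f(M))=0$ for
$j\geq2$. In particular, $\sum_{j\geq1}r_p(\pi_j(\Diff_f(M)))$ is bounded
independently of $p$. By Theorem~\ref{thm:rank}, the corresponding sum for
$\Diff(M)$ is unbounded. So the inclusion cannot be an isomorphism on all
$\pi_j$ with $j\geq1$.
\end{proof}

\end{document}
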